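# Tight Bounds for Distributed Planar Diameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an undirected unweighted planar network with $n$ vertices and diameter $D$. In STOC'19, Li and Parter used metric compression to compute $D$ in $\tilde O(D^5)$ rounds of the CONGEST model. A recent tight bound on the number of distance patterns reduced the exponent, but left a polynomial gap to the trivial $\Omega(D)$ lower bound.

We close this gap up to logarithmic factors. Our starting point is the discovery of Mozes, Wallheimer and Weimann that adjacent vertices have almost the same pattern. We prove the following:

1. The diameter, the radius, all eccentricities and the Wiener index of a planar network can be computed deterministically in $O(D^2\log n)$ rounds.
2. Computing the diameter or the Wiener index takes $\Omega(\min\{D^2,n\}/\log n)$ rounds, even with randomization.

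Hence the round complexity of planar diameter is $\tilde\Theta(\min\{D^2,n\})$.

## 1 Introduction

**Distributed diameter.** In the CONGEST model, each vertex of a graph is a processor, and in each round $O(\log n)$ bits can be sent along each edge. The diameter of a general network can be computed in $O(n)$ rounds [7, 15]. Frischknecht, Holzer and Wattenhofer [3] proved that $\Omega(n/\log n)$ rounds are necessary even when the diameter is constant. Abboud, Censor-Hillel and Khoury [1] proved a near-linear lower bound for sparse networks.

**Planar networks.** Planarity removes such barriers for many global problems. A planar embedding [4], a minimum spanning tree [5] and a DFS tree [6] can all be found in $\tilde O(D)$ rounds. For the diameter, the situation is as follows.

- With edge weights, $\tilde\Theta(n)$ rounds are needed even when the hop-diameter is polylogarithmic (see [17, Section 10.8.2]).
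- Without weights, Li and Parter [10] gave a randomized algorithm with a stated bound of $\tilde O(D^5)$ rounds. We know of no earlier lower bound for this case beyond $\Omega(D)$.

This paper determines the polynomial dependence on $D$ in the unweighted case.

**The Li-Parter algorithm.** The algorithm of [10] recursively cuts the network along separators of $\tilde O(D)$ vertices. Across each separator it exchanges a compressed table of distances. The compression uses *patterns*: the pattern of a vertex is its vector of distances to $k$ given vertices, up to an additive constant.

Li and Parter showed that the $k$ vertices of a face give rise to $O(k^3)$ distinct patterns. Mozes, Wallheimer and Weimann [12] conjectured that the truth is $O(k^2)$, and Fredslund-Hansen, Mozes and Weimann proved it.

**Theorem 1 ([2]).** *Let $s_1,\dots,s_k$ be the vertices of a face of an undirected unweighted plane graph, in cyclic order. As $v$ ranges over all vertices, the vector $\langle d(v,s_{i+1})-d(v,s_i)\rangle_{1\le i<k}$ takes $O(k^2)$ distinct values.*

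As noted in [2], substituting this bound into the Li-Parter algorithm gives the fastest algorithm previously known. The substitution saves a factor of $D$ in the number of patterns.

**Limitations of the known approach.** Theorem 1 is tight, so counting patterns cannot help further. A table that spells out $\Theta(D^2)$ patterns of length $\Theta(D)$ has $\Theta(D^3)$ entries, and it may have to pass through a constant number of edges.

Mozes, Wallheimer and Weimann [12] avoid spelling out the patterns. Using *bisectors*, they show that the binary patterns of adjacent vertices differ in at most two bits. Each distinct pattern can then be stored as a short modification of another. Their construction is sequential and concerns a single face. A distributed algorithm has to detect equal patterns while the data is in transit. It also has to do so in all the pieces of a recursive decomposition at once.

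**Our results and technique.** The *eccentricity* of $u$ is $\max_v d(u,v)$. The diameter is the largest eccentricity and the radius is the smallest. The *Wiener index* is the sum of the distances over all unordered pairs of vertices.

**Theorem 2.** *There is a deterministic $O(D^2\log n)$-round CONGEST algorithm for connected planar networks after which every vertex $u$ knows its eccentricity and $\sum_v d(u,v)$. Consequently, the diameter, the radius and the Wiener index can be computed within the same bound.*

We represent each pattern by a *name* and a *link*, each of $O(\log n)$ bits. The link says how to obtain the pattern from that of a neighbor, and is the idea of [12]. The name is a pair of moments of the pattern. By planarity, distinct patterns have distinct names, so duplicates can be merged on their way up a BFS tree.

We combine this with a decomposition into $O(1)$ intervals of a tour around a BFS tree. It plays the role of the bounded diameter decomposition of [10], and it places the entire boundary of each piece on one face. All local computation takes polynomial time.

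We then show that the quadratic dependence on $D$ is necessary.

**Theorem 3.** *Let $D$ be sufficiently large and let $n\ge 5D$. Consider a randomized CONGEST algorithm that, with probability at least $2/3$, computes the diameter of every $n$-vertex planar network whose diameter is between $D-2$ and $D$. Such an algorithm needs $\Omega(\min\{D^2,n\}/\log n)$ rounds. The same holds for the Wiener index.*

Together with the $O(n)$-round algorithms of [7, 15], the two theorems determine the complexity up to a factor of $O(\log^2 n)$. In particular, planar diameter has no $\tilde O(D)$-round algorithm. When $D=\Theta(\sqrt n)$, it is as hard as in general graphs, up to a logarithmic factor.

## 2 Preliminaries

Let $G=(V,E)$ be a simple connected planar graph with $n\ge2$ vertices and $m$ edges. Vertices have distinct $O(\log n)$-bit identifiers, and a *word* is $O(\log n)$ bits. We write $d_H$ for distances in a graph $H$, and $d$ for $d_G$. Each edge $\{u,v\}$ has two *arcs*, $uv$ and $vu$. The tail of $uv$ is $u$ and its head is $v$.

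Ghaffari and Haeupler [4] give a deterministic $O(D\log n)$-round algorithm after which every vertex knows the clockwise order of its edges in a planar embedding of $G$. We run it first. We also compute a rooted BFS tree $T$ in $O(D)$ rounds.

We use two standard pipelining routines on a rooted tree of depth $h$ (see [14]).

- *Broadcast.* Any $x$ words held by vertices of the tree can be delivered to all of its vertices in $O(h+x)$ rounds.
- *Keyed convergecast.* Suppose each vertex holds a key and a value of $O(1)$ words, and there are $x$ distinct keys. In $O(h+x)$ rounds, the root can learn the sum, minimum or maximum of the values of each key. Every vertex forwards keys in increasing order, and sends a key once each child has sent a key at least as large or has finished.

**The tour.** Order the arcs of $G$ by walking around $T$. If $\{u,v\}\in T$, the successor of $uv$ is the arc after $vu$ in clockwise order around $v$. Otherwise, it is the arc after $uv$ around $u$. This gives a single cycle through all the arcs. We number them $1,\dots,2m$, starting with an arc that leaves the root, and identify each arc with its number.

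The two arcs of a non-tree edge form a *chord*. The tour has two well-known properties.

- **(T1)** Let $\{u,v\}\in T$. In the cyclic order, the arcs after $uv$, up to and including $vu$, are exactly those whose tails lie on $v$'s side of $T-\{u,v\}$.
- **(T2)** Chords do not cross. That is, there are no chords $\{p,p'\}$ and $\{q,q'\}$ with $p<q<p'<q'$.

Each vertex chooses one tree arc leaving it as its *home arc*. Using subtree sums on $T$, in $O(D)$ rounds both endpoints of every arc learn its number and the number of home arcs that precede it.

## 3 A Bisector-Based Approach to Distributed Diameter

In this section we prove Theorem 2. Section 3.1 defines links and names. Sections 3.2 and 3.3 construct the decomposition. Section 3.4 summarizes each piece in $O(D^2)$ words, and Section 3.5 combines the summaries.

### 3.1 Bisectors, links and names

Let $H$ be a connected unweighted plane graph. We say that $s_1,\dots,s_k$ *lie on a face in this order* if there is an open disc, disjoint from $H$, whose boundary meets $H$ exactly in these vertices, in this cyclic order. Define the *offset* and the *pattern* of a vertex $v$ by

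$$o_v=d_H(v,s_1),\qquad p_v[i]=d_H(v,s_i)-o_v\quad(1\le i\le k).$$

This is the prefix-sum form of the vector in Theorem 1.

For vertices $u,v$, let $f_{u,v}(w)=d_H(u,w)-d_H(v,w)$. Thresholding this function defines a cut, whose dual is a bisector of $u$ and $v$. As in [12], the useful fact is that both sides of the cut are connected.

**Lemma 4.** *For all vertices $u,v$ and every real $\lambda$, the set $\{i: f_{u,v}(s_i)>\lambda\}$ is a cyclic interval, possibly empty or full.*

*Proof.* Write $f=f_{u,v}$ and $A=\{w:f(w)>\lambda\}$. If $w'$ lies on a shortest $w$-to-$v$ path, then

$$d_H(v,w')=d_H(v,w)-d_H(w,w')\quad\text{and}\quad d_H(u,w')\ge d_H(u,w)-d_H(w,w').$$

So $f(w')\ge f(w)$. Hence $A$ is empty or induces a connected subgraph containing $v$. Symmetrically, its complement is empty or induces a connected subgraph containing $u$.

If the lemma fails, then four of the $s_i$ alternate between $A$ and its complement in cyclic order. We get two vertex-disjoint paths outside the disc whose endpoints alternate on its boundary. This contradicts the Jordan curve theorem. ∎

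If $u$ and $v$ are adjacent, then $f_{u,v}$ takes values in $\{-1,0,1\}$. Its values on $s_1,\dots,s_k$ are therefore determined by the two cyclic intervals for $\lambda=-1$ and $\lambda=0$. We call this pair of intervals the *link* from $v$ to $u$. Since

$$p_u[i]-p_v[i]=f_{u,v}(s_i)-f_{u,v}(s_1),\tag{1}$$

we obtain the following form of [12, Lemma 2].

**Corollary 5.** *If $u$ and $v$ are adjacent, then $p_u$ is determined by $p_v$ and a link of $O(\log k)$ bits.*

Next, define the *name* of $v$ to be the pair

$$\Big(\sum_i p_v[i],\ \sum_i i\cdot p_v[i]\Big).$$

**Lemma 6.** *Two vertices have the same name if and only if they have the same pattern.*

*Proof.* Equal patterns clearly have equal names. Suppose that $g=p_u-p_v$ is nonzero. By (1) and Lemma 4, applied to $(u,v)$ and to $(v,u)$, both $\{i:g[i]>0\}$ and $\{i:g[i]<0\}$ are cyclic intervals. Neither contains $1$, so they are disjoint ordinary intervals.

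Choose a half-integer $\theta$ that separates them, taking $\theta=1/2$ if one is empty. All the nonzero terms of $\sum_i(i-\theta)g[i]$ have the same sign, and there is at least one such term. Thus $\sum_i g[i]$ and $\sum_i i\cdot g[i]$ cannot both vanish. ∎

The single sign change used here is the pseudoline property of Zheng and Prigan [18]. Identifying a pattern by two moments is modeled on the planar embedding of weakly separated collections by Oh, Postnikov and Speyer [13].

### 3.2 Bags

Let $I$ be a nonempty interval of $\{1,\dots,2m\}$. Start at the tail of its first arc and follow its tree arcs in order. This walk traces a subtree $T[I]$ of $T$. The vertices of $T[I]$ are the tails of the arcs of $I$ and the heads of the tree arcs of $I$. The *spine* of $I$ is the path in $T$ from the first vertex of the walk to the last.

A *bag* $X$ is a set of disjoint intervals whose union contains either both arcs or neither arc of each chord. We also write $X$ for this union. The graph $G_X$ is built as follows.

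- Take a separate copy of $T[I]$ for each interval $I$ of $X$.
- For each chord in $X$, with arcs $uv\in I$ and $vu\in I'$, join the copy of $u$ in $T[I]$ to the copy of $v$ in $T[I']$.

The copies of spine vertices are the *portals* of $X$, and all other vertices of $G_X$ are *inner*. We list the portals as $s_1,\dots,s_k$, taking the intervals in increasing order and each spine from start to end.

We write $d_X$ for distances in $G_X$. When $d$ is applied to copies, it means the distance in $G$ between their originals. Every walk in $G_X$ projects to a walk in $G$, so $d\le d_X$.

**Lemma 7.** *Suppose $v\in V$ has an inner copy in $T[I]$, where $I$ is an interval of a bag $X$. Then every edge of $G$ at $v$ has a copy in $G_X$ incident to this copy of $v$. Moreover, $v\notin T[I']$ for every interval $I'$ disjoint from $I$.*

*Proof.* Let $w$ be the neighbor of $v$ in $T[I]$ in the direction of the spine. The walk of $I$ starts and ends on the spine and visits $v$. It therefore uses $wv$ and later $vw$. By (T1), $I$ contains every arc whose tail is on $v$'s side of $T-\{w,v\}$. In particular, $I$ contains every arc leaving $v$ and every tree arc entering $v$. Both claims follow. ∎

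Thus a path of $G$ can be *lifted* to $G_X$, starting from any copy of one of its vertices or edges, until the lift reaches a portal.

**Lemma 8.** *The graph $G_X$ has a plane drawing in which $s_1,\dots,s_k$ lie on a face in this order.*

*Proof.* Place the points $1,\dots,2m$ on a circle. By (T2), the chords of $X$ can be drawn as disjoint curves outside the circle. For each interval $I$ of $X$, use a straight segment to cut off a cap of the disc that contains exactly the points of $I$. The caps can be chosen pairwise disjoint.

Attach to $T[I]$ a pendant half-edge for each non-tree arc of $I$, in its place in the embedding of $G$. The contour of the resulting plane tree first follows $I$, and then returns along the other side of the spine, where nothing is attached. So this tree can be drawn in the cap with its spine vertices on the straight segment, in order, and its half-edges ending at their points on the circle. The rest of the tree is drawn in the interior of the cap.

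What remains of the disc after removing the caps is the required empty region. ∎

Call $X$ *good* if it has at most $24$ intervals and $G_X$ is connected. The single interval $\{1,\dots,2m\}$ is a good bag. Its graph is $G$, and its only portal is the root of $T$. Patterns, offsets and names in a bag always refer to distances in $G_X$ to its portals.

**Lemma 9.** *If $X$ is good, then $G_X$ has diameter $O(D)$, $O(D)$ portals, and $O(D^2)$ distinct patterns.*

*Proof.* Each $T[I]$ is a subtree of $T$ and so has diameter at most $2D$. This gives the first two claims.

For the third, assume $k\ge2$, since otherwise there is only one pattern. Inside the empty disc of Lemma 8, join every two cyclically consecutive portals $s,s'$ by a new path of length $\max\{2,d_X(s,s')\}$. No distance between old vertices changes, and the new paths bound a face.

Consecutive portals on the same spine contribute $2$ each to the length of this face. There are at most $24$ other pairs, and each contributes $O(D)$. So the face has length $O(D)$. Distances to this face, up to an additive constant, determine the pattern in $G_X$. The claim follows from Theorem 1. ∎

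**Simulation.** Consider a family of bags with pairwise disjoint arc sets. Every edge of $G$ has at most two copies in all their graphs together, since it has only two arcs. Let each vertex of $G$ simulate all its copies. Then one round in all the graphs $G_X$ simultaneously takes $O(1)$ rounds in $G$.

We maintain that every vertex of $G_X$ knows the intervals of $X$, along with the number of home arcs before each interval and within it. From this information, a vertex of $G$ can determine its copies, their incident edges, and which copies are portals.

### 3.3 Splitting a bag

The next lemma expresses the fundamental cycle separator of Lipton and Tarjan [11] in terms of the tour (see [6, 10] for distributed versions). Balancing the boundary along with the size is a standard device (see, e.g., [9]).

**Lemma 10.** *Let $X$ be a good bag with $t\ge2$ home arcs. In $O(D)$ rounds of $G_X$, we can cut its intervals into at most $36$ subintervals and partition these into good bags, each with at most $\lceil t/2\rceil$ home arcs.*

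We call these bags the *children* of $X$.

*Proof.* Let $M\subseteq X$ be a nonempty set of marked arcs. Let $z$ be the half-integer just before the $(\lfloor|M|/2\rfloor+1)$-th mark. By (T2), the chords $\{p,p'\}$ of $X$ with $p<z<p'$ are nested. Call such a chord *heavy* if $[p,p']$ contains more than $|M|/2$ marks, and *light* otherwise. Every light chord is nested inside every heavy one.

Let $a<a'$ be the innermost heavy chord, or $(a,a')=(0,2m+1)$ if there is none. Let $c<c'$ be the outermost light chord, or $c=c'=z$ if there is none. Partition the arcs of $X$ into five classes:

$$X\setminus[a,a'],\qquad X\cap\{a,a'\},\qquad X\cap(a,c),\qquad X\cap[c,c'],\qquad X\cap(c',a').$$

No chord joins two different classes. By (T2), the only possibility is a chord from $(a,c)$ to $(c',a')$. Such a chord would be heavy or light, contradicting the choice of $a$ or of $c$.

The first class has fewer than $|M|/2$ marks and the fourth has at most $|M|/2$. The third lies before $z$ and the fifth lies after $z$. So every class other than $X\cap\{a,a'\}$ has at most $\lceil|M|/2\rceil$ marks. The classes are delimited by at most six cut points.

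Apply this construction to $X$ twice: once marking the home arcs, and once marking the first arc of each interval. Cut the intervals at all the resulting cut points, of which there are at most $12$. This gives at most $36$ subintervals. Call two subintervals adjacent if a chord joins them, and let the children be the connected components.

Each child is a bag with a connected graph, and it lies within one class of each of the two partitions. Home arcs are tree arcs, so none of them is $a$ or $a'$. Hence a child has at most $\lceil t/2\rceil$ home arcs. It also contains at most $\max\{2,\lceil 24/2\rceil\}=12$ first arcs of intervals of $X$. Each of its other subintervals starts at a cut point, so it has at most $24$ intervals in total.

For the implementation, note that each vertex can count the marks of either kind that precede any of its arcs in $X$. So $z$, the two chords, and the counts of home arcs at the cut points are found by $O(1)$ convergecasts and broadcasts on a BFS tree of $G_X$. One more convergecast and broadcast determines which of the $O(1)$ pairs of subintervals are adjacent. ∎

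Start from the bag $\{1,\dots,2m\}$ and split every bag that has at least two home arcs. This yields a hierarchy of depth at most $\lceil\log_2 n\rceil$. The bags of each level have disjoint arc sets.

### 3.4 The digest of a bag

Let $Y$ be a good bag. If the home arc of $v\in V$ lies in an interval $I$ of $Y$, we call the copy of $v$ in $T[I]$ a *resident* of $Y$. Fix a BFS tree of $G_Y$ rooted at $s_1$, so that the depth of a vertex is its offset.

The *digest* of $Y$ consists of the following.

1. The pattern of $s_1$.
2. For each portal, its index, its offset, its name, and the identifier of its original.
3. For each name other than that of $s_1$, the lexicographically smallest triple
$$(o_v,\ \text{name of the parent of }v,\ \text{link from the parent of }v\text{ to }v)$$
over all vertices $v$ of $G_Y$ with that name.
4. For each name, the number of residents with that name, the sum of their offsets, and the maximum of their offsets ($-\infty$ if there are none).

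**Lemma 11.** *The digest of $Y$ has $O(D^2)$ words, and $s_1$ can learn it in $O(D^2)$ rounds of $G_Y$. The digest determines the pattern corresponding to every name, and the distance $d_Y$ between every two portals.*

*Proof.* By Lemmas 6 and 9 there are $O(D^2)$ names. Each name and each link takes $O(1)$ words, which gives the size bound.

The portals learn their indices in $O(D)$ rounds by counting along the spines and summing the spine lengths. Run a BFS from each of the $O(D)$ portals in turn, for a total of $O(D^2)$ rounds. Each vertex now knows its offset, pattern and name. Each vertex sends its $O(D)$ distances to its children in the BFS tree, and they compute their triples. Item 2 is collected in $O(D)$ rounds. Items 3 and 4 are collected in $O(D^2)$ rounds by keyed convergecast, with names as keys.

To decode, process the names in increasing order of their smallest offset. The first name is that of $s_1$, and its pattern is given. For any other name, let $v$ be a vertex that attains its triple. The parent of $v$ has offset $o_v-1$, so the parent's name has already been decoded. Corollary 5 then gives $p_v$, which by Lemma 6 is the pattern of every vertex with this name.

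Finally, $d_Y(s_j,s_i)=o_{s_j}+p_{s_j}[i]$. ∎

### 3.5 A proof of Theorem 2

A shortest path of $G$ may leave a bag, so $d_Y$ can exceed $d$. We correct for this by passing the true distances between portals down the hierarchy.

**Lemma 12.** *Let $X$ be a bag that is split, and let $W\subseteq V$ be the set of originals of the portals of its children. The distances $d$ between the portals of $X$, together with the digests of its children, determine $d$ on $W\times W$.*

*Proof.* Build a weighted graph $K$ on $W$ with two kinds of edges.

- For every two portals $s,s'$ of the same child $Y$, join their originals by an edge of weight $d_Y(s,s')$.
- For every two vertices $a,b\in W$ that are originals of portals of $X$, add an edge of weight $d(a,b)$.

By Lemma 11, $K$ can be computed from the given data. Clearly $d_K\ge d$.

For the reverse inequality, cut a shortest path between two vertices of $W$ at all its vertices in $W$. Let $Q$ be one of the resulting subpaths, with endpoints $a$ and $b$. It suffices to find an edge of $K$ between $a$ and $b$ whose weight is at most the length of $Q$.

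*Case 1: Some edge of $Q$ has an arc in $X$.* This edge has a copy in $G_Y$ for some child $Y$. Lift $Q$ in both directions from this copy. The internal vertices of $Q$ are not in $W$, so the lift meets them as inner vertices and continues until it reaches copies of $a$ and $b$. By Lemma 7, a vertex with an inner copy in a child has no other copy in any child, and so it is not in $W$. Hence the lift ends at two portals of $Y$. This gives an edge of the first kind.

*Case 2: No edge of $Q$ has an arc in $X$.* Both $a$ and $b$ have copies in $G_X$, and each is incident in $G$ to an edge that has no copy in $G_X$. By Lemma 7, these copies are portals of $X$. This gives an edge of the second kind. ∎

**Lemma 13.** *Let $Y\ne Y'$ be children of the same bag, with portals $s_i$ and $s'_j$ respectively. If $u$ is a resident of $Y$ and $v$ is a resident of $Y'$, then*

$$d(u,v)=o_u+o_v+\Phi(p_u,p_v),\qquad\text{where}\quad \Phi(p,p')=\min_{i,j}\big(p[i]+d(s_i,s'_j)+p'[j]\big).$$

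*Proof.* The right-hand side equals $\min_{i,j}\big(d_Y(u,s_i)+d(s_i,s'_j)+d_{Y'}(s'_j,v)\big)$, which is at least $d(u,v)$.

Let $w_0,\dots,w_\ell$ be a shortest path in $G$ from the original of $u$ to the original of $v$. Lift it to $G_Y$, starting from $u$, until it first reaches a portal. By Lemma 7, a vertex that the lift meets as an inner vertex has no copy in $G_{Y'}$. Since $w_\ell$ has such a copy, the lift does reach a portal $s_i$, say at $w_\alpha$.

Symmetrically, the backward lift from $v$ in $G_{Y'}$ reaches a portal $s'_j$ at some $w_\beta$. None of $w_0,\dots,w_{\alpha-1}$ has a copy in $G_{Y'}$, so $\beta\ge\alpha$. The term for this pair $i,j$ is therefore at most $\alpha+(\beta-\alpha)+(\ell-\beta)=\ell$. ∎

**The algorithm.** Process the hierarchy one level at a time, starting from the top. Maintain the invariant that every vertex of $G_X$ knows the distances $d$ between the portals of $X$. This is trivial at the top, where there is one portal. For all bags $X$ of the current level that have at least two home arcs, do the following in parallel.

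1. Split $X$ using Lemma 10.
2. Compute the digest of each child using Lemma 11.
3. Broadcast these digests, of which there are at most $36$, on a BFS tree of $G_X$. Every vertex of $G$ that has a copy in a child also has one in $G_X$.
4. Apply Lemma 12 locally at every vertex. This establishes the invariant for the children.
5. Let $u$ be a resident of a child $Y$. For every other child $Y'$ and every pattern $p$ of $Y'$, let $N$, $\Sigma$ and $\Lambda$ be the count, the sum and the maximum recorded in item 4 of the digest of $Y'$. By Lemma 13, the distances from $u$ to the residents of $Y'$ with pattern $p$ have
$$\text{maximum }\ o_u+\Phi(p_u,p)+\Lambda\qquad\text{and sum }\ N\big(o_u+\Phi(p_u,p)\big)+\Sigma.$$
The original of $u$ updates a running maximum and a running sum with these values.

For any two distinct vertices of $G$, exactly one bag contains both their home arcs and sends them to different children. Hence each vertex counts its distance to every other vertex exactly once, and it ends with its eccentricity and its sum of distances.

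By the simulation of Section 3.2, each level takes $O(D^2)$ rounds of $G$. The end of each step is detected in $O(D)$ rounds using $T$. There are $O(\log n)$ levels, and the preprocessing takes $O(D\log n)$ rounds. A final convergecast and broadcast on $T$ gives the diameter, the radius and the Wiener index. This proves Theorem 2. ∎

## 4 An $\tilde\Omega(D^2)$ Lower Bound

In this section we prove Theorem 3. Following the framework of [3], we reduce from set disjointness. Alice and Bob hold subsets $S_A$ and $S_B$ of a universe of size $N$, and must decide whether the subsets intersect. Any randomized protocol with error at most $1/3$ exchanges $\Omega(N)$ bits [8, 16].

The construction uses the fact that three vertices of a face already give rise to $\Theta(D^2)$ patterns. All of these patterns can therefore be placed behind a cut of three edges.

Set $q=\lfloor\min\{D,\sqrt n\}/12\rfloor$ and $L=D-4q-2$. The *triangular grid* has vertex set

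$$\{x\in\mathbb Z_{\ge0}^3:\ x_1+x_2+x_3=3q\}.$$

Two vertices are adjacent if one is obtained from the other by moving one unit between two coordinates. Its *corners* are $c_i=3q\,e_i$, where $e_i$ is the $i$-th unit vector. The distance between $x$ and $y$ in the grid is $\|x-y\|_1/2\le 3q$, and the distance from $x$ to $c_i$ is $3q-x_i$.

Take two copies $A$ and $B$ of the grid. For each $i$, join the two copies of $c_i$ by a path of length $L$, called a *connector*. The resulting graph $G_0$ is planar, since it is a subdivided triangular prism with its two triangles filled in.

Let $U$ be the set of grid points whose coordinates are all at most $2q$. Then $|U|=3q^2+3q+1$. For $y\in U$, let $\bar y=(2q,2q,2q)-y$, which is also in $U$. Write $\mu(z)=\max_i z_i$.

**Lemma 14.** *For $x,y\in U$, the distance in $G_0$ from $x\in A$ to $\bar y\in B$ is $D-2-\mu(x-y)$. The diameter of $G_0$ is $D-2$, and it is attained exactly by the pairs $(x\in A,\ \bar x\in B)$ with $x\in U$.*

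*Proof.* A detour between two corners of $A$ through $B$ has length at least $3q+2L$, whereas their distance within $A$ is $3q$. So a shortest path from $x\in A$ to $w\in B$ uses exactly one connector, and its length is

$$\min_i\,(3q-x_i+L+3q-w_i)=6q+L-\mu(x+w).$$

Taking $w=\bar y$ gives the first claim. The coordinates of $x+w$ sum to $6q$, so $\mu(x+w)\ge2q$. Equality holds exactly when $x\in U$ and $w=\bar x$.

All other pairs are at distance at most $3q+L<D-2$. Indeed, two vertices of the same grid are within distance $3q$. A connector vertex is within $L+3q$ of every grid vertex. Any two connector vertices lie on a common cycle of length $6q+2L$. ∎

In both reductions below, the players attach at most $4|U|$ leaves to $G_0$, and the number of these leaves does not depend on the inputs. The number of vertices is then at most $45q^2+3D\le n$. We reach exactly $n$ vertices by attaching further leaves to $c_1\in A$. The network is planar, and by Lemma 14 its diameter is between $D-2$ and $D$.

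Bob simulates $B$ and its leaves, and Alice simulates the rest. Only three edges join their parts. They can therefore simulate an $R$-round algorithm by exchanging $O(R\log n)$ bits.

**The diameter.** Let the universe be $U$. For each $x\in U$, Alice attaches a leaf to $x\in A$ if $x\in S_A$, and to $c_1\in A$ otherwise. Bob attaches a leaf to $\bar x\in B$ if $x\in S_B$, and to $c_1\in B$ otherwise.

The corners are not in $U$. So by Lemma 14, the diameter is $D$ if and only if $S_A\cap S_B\neq\emptyset$. Hence $R\log n=\Omega(q^2)=\Omega(\min\{D^2,n\})$.

**The Wiener index.** Here we need to isolate the contribution of the pairs $(x,\bar x)$ from a sum. Let $r_i=3e_i-(1,1,1)$, and define

$$F(z)=\sum_{i=1}^3\big(\mu(z+r_i)-\mu(z-r_i)\big).$$

**Lemma 15.** *We have $F(0)=3$. If $z\neq0$ has even coordinates that sum to zero, then $F(z)=0$.*

*Proof.* The first claim holds because $\mu(r_i)=2$ and $\mu(-r_i)=1$.

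For the second, assume by symmetry that $z_1$ is the largest coordinate and $z_3$ is the smallest. Then $z_1-z_3\ge4$. Adding $\pm r_i$ changes this difference by at most $3$. So at all six points $z\pm r_i$, the function $\mu$ is the maximum of the first two coordinates.

In these two coordinates, $r_1+r_2$ equals $(1,1)$ and $2r_3$ equals $(-2,-2)$. Therefore

$$\mu(z+r_1)-\mu(z-r_2)=1,\qquad \mu(z+r_2)-\mu(z-r_1)=1,\qquad \mu(z+r_3)-\mu(z-r_3)=-2.$$

The three differences sum to zero. ∎

Let the universe be the set $U'$ of points $x\in U$ such that, for every $i$, the number $x_i-q$ is even and has absolute value at most $q-2$. It has $\Theta(q^2)$ elements, and $s\pm r_i\in U$ for every $s\in U'$. Alice attaches to each $x\in U$ in $A$ exactly

$$\alpha(x)=3+|\{i: x-r_i\in S_A\}|-|\{i:x+r_i\in S_A\}|\ \ge 0$$

leaves, for a total of $3|U|$. Call them *Alice's leaves*. Bob attaches one leaf for each element of $U'$, as in the previous reduction. Call his leaves that correspond to $S_B$ *active*.

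By Lemmas 14 and 15, the sum of the distances between Alice's leaves and the active leaves is

$$Z=\sum_{y\in S_B}\sum_{x\in U}\alpha(x)\big(D-\mu(x-y)\big)=3\sum_{y\in S_B}\sum_{x\in U}\big(D-\mu(x-y)\big)-3\,|S_A\cap S_B|.$$

Bob knows the double sum on the right, so $Z$ tells him whether the sets intersect.

It remains to extract $Z$ from the Wiener index. Bob can compute the contribution of all pairs that contain none of Alice's leaves. Once Alice is told $|S_B|$, she can compute the contribution of all pairs that contain one of her leaves and no active leaf. The remaining pairs contribute exactly $Z$. So $O(\log n)$ additional bits suffice, and again $R=\Omega(q^2/\log n)$. This proves Theorem 3. ∎

## 5 Conclusions

We have shown that computing the diameter of an unweighted planar network takes $\tilde\Theta(\min\{D^2,n\})$ rounds, and that the same holds for all eccentricities and for the Wiener index. Both bounds reflect the number of distinct patterns. Links and names allow each of the $O(D^2)$ patterns to be sent in $O(1)$ words, and the lower bound shows that a constant number of bits per pattern must cross a small cut.

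Two questions remain. The first is to close the $O(\log^2 n)$ gap between the bounds. The second concerns the radius, to which Theorem 2 applies but our reductions do not.

**Conjecture.** *Computing the radius of an unweighted planar network requires $\tilde\Omega(\min\{D^2,n\})$ rounds.*
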